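\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Nonlinear stability and modulation of periodic wave trains\\
of the Korteweg-de Vries/Kuramoto-Sivashinsky equation,\\
uniformly in the Korteweg-de Vries limit}
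\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{\bf MR Subject Classification}: 35B35, 35B10, 35B25, 35Q53.
\end{center}

\begin{abstract}
We prove that the periodic wave trains of the equation
$u_t+uu_x+u_{xxx}+\delta(u_{xx}+u_{xxxx})=0$
that are spectrally stable in the limit $\delta\to0$ are nonlinearly asymptotically stable, up to a modulation of phase, in neighborhoods that do not shrink with $\delta$. More generally, we let wavelength, mean and amplitude vary by a small $\delta$-independent amount over $1/\delta$ periods. We show that Whitham's modulation system of relaxation type, previously justified at the spectral level, then describes the solution for all $t\ge0$ with an error $O(\delta^{1/2})$. By Barker's verification of the spectral hypotheses, the results apply to all periods between $8.45$ and $26.05$. The difficulty is that the damping is of order $\delta$ while the nonlinearity is of order one. We overcome it with a conserved quantity of the Korteweg-de Vries equation, corrected so that its dissipation rate is given by the first-order shifts of the Bloch eigenvalues.
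\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we describe the nonlinear dynamics near stable wave trains of the Korteweg-de Vries/Kuramoto-Sivashinsky (KdV-KS) equation
\begin{equation}\label{ks}
u_t+uu_x+u_{xxx}+\delta(u_{xx}+u_{xxxx})=0,\qquad t>0,\ x\in\R,
\end{equation}
by estimates that are uniform both in time and in $0<\delta\ll1$. This is the amplitude equation for a film on an incline just past the threshold at which flat flow destabilizes, and $\delta$ measures the distance to that threshold \cite{BJNRZ2}. Small $\delta$ is thus the regime for which the model is derived. At $\delta=0$ it becomes the Korteweg-de Vries (KdV) equation.

We first recall the waves and the spectral hypotheses. For each $X>2\pi$, a selection principle singles out a KdV cnoidal wave of period $X$ that continues to a solution $U^\delta((x-c^\delta t)/X)$ of \eqref{ks}, with $U^\delta$ of period one \cite{EMR}. The linearized operator is
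\[
L^\delta w=-D\big((U^\delta-c^\delta)w+D^2w+\delta(Dw+D^3w)\big),\qquad D=X^{-1}\partial_y ,
\]
and its Bloch operators $L^\delta_\xi=e^{-i\xi y}L^\delta e^{i\xi y}$, $|\xi|\le\pi$, act on $1$-periodic functions. The spectrum of $L^0_\xi$ is imaginary \cite{BD}. A simple eigenvalue $\lambda_0$, with right and left eigenfunctions $w$ and $\tilde w$, moves to $\lambda_0+\delta\lambda_1+O(\delta^2)$, where
$\lambda_1=(\tilde w,\partial_\delta L^\delta_\xi|_{\delta=0}\,w)/(\tilde w,w)$. We assume throughout:
\begin{itemize}
\item (A) For every $\xi$, the nonzero eigenvalues of $L^0_\xi$ are simple.
\item (S) $\Ind(X):=\sup\{\Re\lambda_1:\ |\xi|\le\pi,\ \lambda_0\in\sigma(L^0_\xi)\setminus\{0\}\}<0$.
\end{itemize}

These conditions have a long history. A band of stable periods was observed numerically in \cite{CDK}, and Bar and Nepomnyashchy \cite{BN} derived and evaluated $\lambda_1$. Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ1} proved that (A) and (S) imply diffusive spectral stability for small $\delta$. Barker \cite{B} then showed by interval arithmetic that both hold for $X\in(X_l,X_r)$, where $X_l\in[8.43,8.45]$ and $X_r\in[26.0573,26.0575]$, and that $\Ind>0$ on either side of this interval; see also \cite[\S1.1]{BJNRZ2}.

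For each fixed $\delta$, diffusive spectral stability implies nonlinear stability \cite{BJNRZ1,JNRZ2}. Those proofs use linear decay to absorb the nonlinearity, and their constants depend on $\delta$. Decay only begins at times $1/\delta$, whereas a perturbation of size $\eps$ can feel the nonlinearity by time $1/\eps$. So they leave open the possibility that the basin of attraction collapses as $\delta\to0$. At $\delta=0$, Rodrigues \cite{R} obtained linear stability, and Bukieda and de Rijk \cite{BdR} recently proved nonlinear stability up to phase modulation under localized perturbations. The latter proof rests on a conservation law that \eqref{ks} destroys, and gives no decay.

Our first result shows that the basin does not collapse. Given a solution $u$ and increasing diffeomorphisms $\Psi(t,\cdot)$ of $\R$, set
\[
Z(t)=\big(u(t,\Psi(t,\cdot)),\ \Psi_y(t,\cdot),\ \Psi_t(t,\cdot)\big).
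\]
The wave train corresponds to $\Psi=Xy+c^\delta t$, that is, to $Z^\delta=(U^\delta,X,c^\delta)$.

\begin{theorem}[Uniform stability]\label{t1}
Assume (A) and (S). There exist $\eta_0,\delta_0,\theta,C>0$ such that, if $0<\delta\le\delta_0$ and
$\|w_0\|_{H^2}+\delta\|w_0\|_{L^1}\le\eta_0$,
then the solution of \eqref{ks} with $u(0,Xy)=U^\delta(y)+w_0(y)$ is global and, for a suitable $\Psi$ and all $t\ge0$,
\[
\|Z(t)-Z^\delta\|_{H^2}\le C\min\Big\{\|w_0\|_{H^2},\ e^{-\theta\delta t}\|w_0\|_{H^2}+\frac{\delta^{1/2}\|w_0\|_{L^1\cap H^2}}{(1+\delta t)^{1/4}}\Big\}.
\]
\end{theorem}

Our second result concerns modulations. Label a cnoidal wave by $z=(z_1,z_2,z_3)$, its wavelength and the integrals of $U$ and $U^2/2$ over one wavelength. Let $c(z)$ be its speed and $U(y;z)$ its even $1$-periodic profile with crest at $y=0$, and let $\av{\cdot}$ denote the mean in $y$. Averaging \eqref{ks} on the scales $(T,Y)=(\delta t,\delta y)$ gives
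\begin{equation}\label{wh}
\partial_Tz+\partial_Y\bar F(z)=\bar S(z)e_3,
\end{equation}
\[
\bar F=\Big(-c,\ \big\langle\tfrac12U^2-cU\big\rangle,\ \big\langle\tfrac13U^3-\tfrac12cU^2-\tfrac32U_x^2\big\rangle\Big),\qquad
\bar S=z_1\av{U_x^2-U_{xx}^2}.
\]
This is Whitham's system for KdV \cite{W} with a relaxation term, written with the slow phase $Y$ as space variable. It was derived formally by Noble and Rodrigues \cite{NR} and linked to the spectrum at the origin in \cite{JNRZ1}. The selection principle says that the label $z_*$ of $U^0$ is an equilibrium. To a solution $z=z(\delta t,\delta y)$ we associate
\[
Z^{\rm mod}=(u^{\rm mod},J^{\rm mod},\sigma^{\rm mod})=Z^\delta+\big(U(y;z),z_1,c(z)\big)-\big(U(y;z_*),X,c(z_*)\big).
\]

\begin{theorem}[Validity of the modulation system for all time]\label{t2}
Assume (A) and (S). There exist an integer $n$ and $\eta_0,\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$, and suppose that
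\[
\eta:=\|z(0)-z_*\|_{L^1\cap H^n},\qquad E_0:=\eta+\|w_0\|_{H^2}+\delta\|w_0\|_{L^1}\le\eta_0 .
\]
Set $\Psi_0(y)=\int_0^yz_1(0,\delta y')\,dy'$. Then the solution $z$ of \eqref{wh} and the solution $u$ of \eqref{ks} with $u(0,\Psi_0(y))=u^{\rm mod}(0,y)+w_0(y)$ are global and, for a suitable $\Psi$ and all $t\ge0$,
\begin{align}
\|Z(t)-Z^{\rm mod}(t)\|_{H^2}&\le C\big(\|w_0\|_{H^2}+\delta^{1/2}E_0\big),\label{main1}\\
\|Z(t)-Z^\delta\|_{H^2}&\le CE_0\,\delta^{-1/2}(1+\delta t)^{-1/4}.\label{main2}
\end{align}
\end{theorem}

The modulation in Theorem \ref{t2} has amplitude of order $\eta$ and $H^2$ norm of order $\eta\delta^{-1/2}$, and it may displace the phase by $\eta/\delta$ periods. For $w_0=0$, \eqref{main1} gives
\[
\sup_{t\ge0,\ y\in\R}\big|u(t,\Psi(t,y))-U(y;z(\delta t,\delta y))\big|\le C\delta^{1/2},
\]
and \eqref{main2} shows that the solution eventually returns to the wave train. By comparison, the Whitham approximation theorems of \cite{DS,BKZ} concern Schr\"odinger plane waves on bounded intervals of slow time, and the large-time description in \cite{JNRZ2} is for a fixed parabolic equation.

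The proof has three steps. First, we use the phase as independent variable, as in \cite{DSSS,JNRZ2}, and measure the distance to a modulated wave by a relative energy in the sense of Dafermos \cite{Da}. It is built on the $H^2$ conservation law of KdV, whose second variation is known to be nonnegative \cite{DK,ND,BdR}. All terms in its time derivative, including the nonlinear ones, then carry a factor $\delta$.

Second, the quadratic part of this derivative need not be negative, but its diagonal entries in the KdV eigenbasis are the numbers $\Re\lambda_1$. We remove the other entries by correctors. Near $\xi=0$, where three eigenvalues meet, the corrector has the form used by Shizuta and Kawashima \cite{SK} and size $\delta/\xi$. This singularity is harmless because we evaluate the corrector on exact nonlinear conserved densities. The outcome is a damping estimate of the type used in \cite{MZ}, uniform in $\delta$, that leaves only the frequencies $|\xi|\lesssim\delta$ uncontrolled.

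Third, on those frequencies the equation reduces to a $3\times3$ relaxation system, and we conclude by Duhamel's formula.

\subsection{Discussion and open problems}

The proofs below are analytical; computer assistance enters only through the verification of (A) and (S) in \cite{B}. Apart from the known facts in Proposition \ref{known}, we use the integrability of KdV only through one additional conservation law. It is natural to ask for the same uniformity for St.~Venant roll waves near onset, whose spectral stability is also decided by (A) and (S) \cite{BJNRZ2}.

Two restrictions remain. The modulations are small, although independently of $\delta$; larger ones may break, and we say nothing about what follows. We also do not remove the weak localization condition $\delta\|w_0\|_{L^1}\le\eta_0$.

\medskip
{\bf Plan of the paper}. In Section \ref{s2} we introduce phase coordinates and construct approximate solutions. Section \ref{s3} treats the relative energy. In Section \ref{s4} we analyze the linearized operator, construct the correctors and solve \eqref{wh} globally. The theorems are proved in Section \ref{s5}. The appendix factors the second variation of the energy.

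\section{Expansion of modulated wave trains in the KdV limit}\label{s2}

Implicit constants are independent of $\delta$, $t$ and the data, and $\theta$ denotes small positive constants of the same kind. Only finitely many derivatives are used. We take $n$ large enough to supply them, and ``smooth'' means $C^r$ for a fixed large $r$. We rely on the following known facts, of which (ii) and (iii) are also recorded in \cite[\S1.1]{BJNRZ2}.

\begin{proposition}\label{known}
\emph{(i) (\cite[\S5.1]{BrJK})} Cnoidal waves modulo translation are smoothly parametrized by $z$. The periodic kernel of $\partial_x^2+U-c$ is spanned by $U_x$.

\emph{(ii) (\cite{BD})} Zero is an eigenvalue of $L^0_\xi$ only for $\xi=0$. The three eigenvalues that bifurcate from it have the form $-i\alpha_j\xi+O(\xi^2)$, with $\alpha_j$ real and distinct.

\emph{(iii) (\cite{EMR,JNRZ1})} For any $r$, the family $(U^\delta,c^\delta)$ is $C^r$ in $(y,\delta)$ for small $\delta\ge0$, and
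\[
U^\delta=U(\cdot;z_*)+\delta U^{(1)}+\delta^2U^{(2)}+O(\delta^3),\qquad c^\delta=c(z_*)+\delta^2c^{(2)}+O(\delta^3),
\]
with $U^{(1)}$ odd, $U^{(2)}$ even and $\bar S(z_*)=0$.
\end{proposition}

Let $\Phi(y)=\sin2\pi y$. As $U(\cdot;z_*)$ decreases on $(0,\frac12)$, the number $\kappa=\av{\Phi DU^\delta}$ is bounded away from zero. Translating $U^\delta$ by $O(\delta)$, we arrange that $\av{\Phi U^\delta}=0$. By parity this shift has no $\delta^2$ term, so (iii) is preserved.

\subsection{Phase coordinates}

Write $Z=(u,J,\sigma)$, $W=(u,J)$ and $D=J^{-1}\partial_y$, where $u$ now stands for $u(t,\Psi(t,y))$. Then \eqref{ks} becomes
\begin{equation}\label{lag}
u_t=f(Z):=(\sigma-u)Du-D^3u-\delta(D^2u+D^4u),\qquad J_t=\sigma_y .
\end{equation}
If the first equation holds only up to a residual, $u_t=f(Z)+R$, then
\begin{equation}\label{bal}
\partial_tm(W)+\partial_yF(Z)=\delta S(W)e_3+(0,J,Ju)R,
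\end{equation}
where $m=(J,Ju,\frac12Ju^2)$, $S=J((Du)^2-(D^2u)^2)$, $F_1=-\sigma$, and
\begin{align*}
F_2&=\tfrac12u^2+D^2u-\sigma u+\delta(Du+D^3u),\\
F_3&=\tfrac13u^3+uD^2u-\tfrac12(Du)^2-\tfrac12\sigma u^2+\delta(uDu+uD^3u-Du\,D^2u).
\end{align*}
For any differential expression $g$ we write $g(Z|Z')=g(Z)-g(Z')-g'(Z')(Z-Z')$.

Let $P$ be the Fourier projection onto $|\xi|\le1$. On $\Ran P$, the $L^2$ norm controls all Sobolev norms. We set
\[
\cX^j=\{(v,k)\in H^j\times\Ran P:\ P(\Phi v)=0\},\qquad\|(v,k)\|_j=\|v\|_{H^j}+\|k\|_{L^2},
\]
and call $Z$ \emph{normalized} if $W-W^\delta\in\cX^2$ and $\sigma-c^\delta\in\Ran P$. This condition will fix $\Psi$.

The Bloch transform $\check g(\xi,y)=\sum_j\hat g(\xi+2\pi j)e^{2\pi ijy}$ satisfies $\av{\check g(\xi)}=\hat g(\xi)$; we normalize $d\xi$ so that it is unitary. It decomposes $\cX^j$ into fibers
\[
\cX^j_\xi=\{(v,k)\in H^j_{\rm per}\times\C:\av{\Phi v}=0\}\quad(|\xi|\le1),\qquad
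\cX^j_\xi=H^j_{\rm per}\times\{0\}\quad(|\xi|>1).
\]
Operators and forms that commute with integer translations decompose accordingly, and a subscript $\xi$ denotes their fibers. In compactness arguments we treat $\{|\xi|\le1\}$ and $\{1\le|\xi|\le\pi\}$ separately; on each the fiber is a fixed space. A \emph{smooth functional} is a map $(v,k)\mapsto\av{\chi v}+\gamma k$ with $\chi$ smooth and periodic.

\subsection{Approximate solutions}

Let $z$ solve \eqref{wh} with
\begin{equation}\label{zdecay}
\|z(T)-z_*\|_{H^n}\lesssim\eta(1+T)^{-1/4},\qquad T\ge0,
\end{equation}
and $\eta$ small. Proposition \ref{global} provides such solutions. Set
\[
\mu=\eta\,\delta^{-1/2}(1+T)^{-1/4},\qquad\varrho=\delta^2\mu .
\]
By a \emph{profile} we mean a smooth function of $y$, of $\delta$ and of a finite jet $(z,z_Y,\dots)$, periodic in $y$ and evaluated at $(T,Y)=(\delta t,\delta y)$. Derivatives in $T$ are eliminated by \eqref{wh}. A profile that vanishes for $z\equiv z_*$ is $O(\eta)$ in $C^j$ and $O(\mu)$ in $H^j$.

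\begin{proposition}\label{approx}
There is a normalized $Z^a$ with $J^a_t=\sigma^a_y$ such that $R=u^a_t-f(Z^a)$ satisfies:
\begin{itemize}
\item[(a)] $Z^a=\tilde Z+O(\delta^3\mu)$ in $H^8$, where $\tilde Z$ is a profile that equals $(U(y;z),z_1,c(z))$ for $\delta=0$ and $Z^\delta$ for $z\equiv z_*$. Moreover $\|Z^a-Z^{\rm mod}\|_{H^2}\lesssim\delta\mu$.
\item[(b)] $\|R\|_{H^2}\lesssim\delta\varrho$.
\item[(c)] $P(J^aR)=\partial_tr_1+\partial_yr_2$, with $\|r_1\|_{L^2}+\|r_2\|_{L^2}\lesssim\varrho$.
\end{itemize}
If $\eta=0$, then $Z^a=Z^\delta$.
\end{proposition}

\begin{proof}
Put $\tilde J=z_1$ and $\tilde\sigma=c^\delta+c(z)-c(z_*)$, so that $\tilde J_t=\tilde\sigma_y$ by \eqref{wh}. We look for $U_0+\delta U_1+\delta^2U_2$, with $U_0=U(y;z)$, solving the first equation of \eqref{lag} up to $O(\delta^3)$. At order $\delta^j$ this reads $L_zU_j=g_j$, where $L_z=-\partial_x(\partial_x^2+U-c)$, $\partial_x=z_1^{-1}\partial_y$, and $g_j$ depends on the earlier terms. By Proposition \ref{known}(i), $L_z$ has range $\{1,U\}^\perp$ and a two-dimensional kernel, spanned by $U_y$ and an even function. It exchanges even and odd functions.

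On profiles, the reflection $(y,\delta)\mapsto(-y,-\delta)$ reverses the signs of $\partial_t=\delta\partial_T$ and $D=J^{-1}(\partial_y+\delta\partial_Y)$. Hence $g_1$ is even. Averaging \eqref{bal} at order $\delta$ shows that $\av{g_1}=\av{Ug_1}=0$ are the last two equations of \eqref{wh}. So there is a unique odd solution $U_1$ with $\av{\Phi U_1}=0$. Then $g_2$ is odd, hence in the range, and there is an even solution $U_2$ depending smoothly on the jet of $z$. Denote by $U_j^*$ the values at $z\equiv z_*$. We have $U_1^*=U^{(1)}$, and we choose the kernel component of $U_2$ so that $U_2^*=U^{(2)}$. Define
\[
\tilde u=U^\delta+\sum_{j=0}^2\delta^j(U_j-U_j^*)=\sum_{j=0}^2\delta^jU_j+O(\delta^3).
\]
The residual of $\tilde Z=(\tilde u,\tilde J,\tilde\sigma)$ is $\delta^3$ times a profile, and it vanishes for $z\equiv z_*$.

Next we normalize, setting
\[
u^a=\tilde u-2\Phi P\big(\Phi(\tilde u-U^\delta)\big),\quad J^a=X+P(\tilde J-X),\quad\sigma^a=c^\delta+P(\tilde\sigma-c^\delta).
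\]
Since $2P\Phi^2P=P$, the triple $Z^a$ is normalized. Consider a profile $g$ vanishing for $z\equiv z_*$. If $\av g=0$ then $Pg$, and if $g$ is independent of the fast variable then $(1-P)g$, involves only $Y$-frequencies $\gtrsim1/\delta$ of the Fourier coefficients of $g$. It is therefore $O(\delta^3\mu)$ in $H^8$, together with its time derivative. As $\av{\Phi U_j}=0$ for each $j$, this applies to $Z^a-\tilde Z$ and gives (a) and (b).

By \eqref{bal} and \eqref{wh}, the identity in (c) holds with
\begin{align*}
r_1&=P\big[J^au^a-XU^\delta-(z_2-z_{*,2})\big],\\
r_2&=P\big[F_2(Z^a)-F_2(Z^\delta)-(\bar F_2(z)-\bar F_2(z_*))\big].
\end{align*}
Up to $O(\delta^3\mu)$ we may replace $Z^a$ by $\tilde Z$, and then each bracket by its mean in the fast variable. Both $\tilde J\tilde u$ and $F_2(\tilde Z)$ are invariant under the reflection up to $O(\delta^3)$, so their terms of order $\delta$ are odd. The means are thus $\delta^2$ times profiles that vanish for $z\equiv z_*$. This proves (c).
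\end{proof}

\subsection{Perturbation equations}

Write $f'(Z^\delta)(v,k,s)=L^\delta v+\tilde L^\delta k+sDU^\delta$ and $\cN[Z]=f(Z|Z^\delta)$. Note that $P(\Phi DU^\delta s)=\kappa s$ for $s\in\Ran P$. Define
\[
\gamma(g)=-\kappa^{-1}P(\Phi g),\qquad\Gamma g=\big(g+\gamma(g)DU^\delta,\ \partial_y\gamma(g)\big),
\]
and, for $V=(v,k)$,
\[
s^\delta(V)=\gamma(L^\delta v+\tilde L^\delta k),\qquad\cL^\delta V=\Gamma(L^\delta v+\tilde L^\delta k).
\]
If $Z$ is normalized and solves \eqref{lag} with residual $R$, then $P(\Phi u_t)=0$, which gives
\begin{equation}\label{pert}
\begin{aligned}
\sigma-c^\delta&=s^\delta(W-W^\delta)+\gamma(\cN[Z]+R),\\
W_t&=\cL^\delta(W-W^\delta)+\Gamma(\cN[Z]+R).
\end{aligned}
\end{equation}

From now on $Z$ is a normalized exact solution, $R$ is the residual of $Z^a$, and
\[
V=(v,k)=W-W^a,\qquad s=\sigma-\sigma^a,\qquad\fn=\|V\|_2+\|s\|_{L^2}.
\]
Since $f$ is affine in $\sigma$, the condition $P(\Phi v_t)=0$ reads
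\[
P(\Phi Du\,s)=-P\big(\Phi(f(W,\sigma^a)-f(W^a,\sigma^a)-R)\big).
\]
The operator acting on $s$ is $\kappa+O(\eta+\|V\|_2)$. Therefore, for small $\eta$ and $\|V\|_2$,
\begin{equation}\label{s}
\fn\lesssim\|V\|_2+\delta\varrho .
\end{equation}

A \emph{test} of $g$ is a function $\cT g(\xi)=\av{\chi_\xi\,\check g(\xi)}$, with $\chi_\xi$ periodic and bounded in $C^2$ uniformly in $(\xi,\delta)$.

\begin{lemma}\label{quad}
Let $q[Z]$ be one of $\cN[Z]$, $m(W|W^\delta)$, $F(Z|Z^\delta)$, $S(W|W^\delta)$. For small $\eta$ and $\fn$,
\begin{gather*}
\|\cT q[Z]\|_{L^\infty_\xi}\lesssim(\mu+\fn)^2,\qquad\|\cT q[Z^a]\|_{L^2_\xi}\lesssim\eta\mu,\\
\|\cT(q[Z]-q[Z^a])\|_{L^\infty_\xi}\lesssim(\mu+\fn)\fn,\qquad
\|\cT(q[Z]-q[Z^a])\|_{L^2_\xi}\lesssim(\eta+\fn)\fn .
\end{gather*}
\end{lemma}

\begin{proof}
Derivatives of $u$ of order three and four occur linearly in $f$ and $F$. So $q=\sum_{j\le2}\partial_y^jq_j$, where $q_j$ is a smooth function of a jet of $Z-Z^\delta$ that contains at most two derivatives of $u$. It vanishes to second order and is at most quadratic in the second derivative of $u$. Let $\mathbf j^a$ and $\mathbf j$ be these jets of $Z^a-Z^\delta$ and $Z-Z^a$. All their entries except $v_{yy}$ are uniformly small. Hence
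\[
|q_j[Z^a]|\lesssim|\mathbf j^a|^2,\qquad|q_j[Z]-q_j[Z^a]|\lesssim|\mathbf j^a||\mathbf j|+|\mathbf j|^2 .
\]
We have $\|\mathbf j^a\|_{L^\infty}\lesssim\eta$, $\|\mathbf j^a\|_{L^2}\lesssim\mu$ and $\|\mathbf j\|_{L^2}\lesssim\fn$. After integration by parts, $g\mapsto\cT\partial_y^jg$ maps $L^2$ to $L^2_\xi$ and $L^1$ to $L^\infty_\xi\subset L^2_\xi$. The four bounds follow.
\end{proof}

In particular, by \eqref{pert},
\begin{equation}\label{s2eq}
\|s-s^0(V)\|_{L^2}\lesssim(\eta+\delta+\fn)\fn+\delta\varrho .
\end{equation}

\section{The relative energy}\label{s3}

\subsection{Coercivity}

The KdV equation has the conserved densities
\[
\rho_1=u,\quad\rho_2=\tfrac12u^2,\quad\rho_3=\tfrac12u_x^2-\tfrac16u^3,\quad\rho_4=\tfrac12u_{xx}^2-\tfrac56uu_x^2+\tfrac5{72}u^4 .
\]
For a cnoidal wave $U$, put $\fa w=w_{xx}+(U-c)w$ and $\fb w=U_xw_x-U_{xx}w$. Then $\fa U_x=\fb U_x=0$ and $(\fb w)_x=U_x\fa w$. The next lemma is proved in Appendix \ref{app}.

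\begin{lemma}\label{sos}
There are smooth functions $a_j(z)$ such that $U(\cdot;z)$ is a critical point of $\int(\rho_4+\sum_{j\le3}a_j(z)\rho_j)\,dx$, with second variation
\begin{equation}\label{squares}
\frac12\int|\fa w-h_2\fb w|^2+|\fa w-h_3\fb w|^2\,dx .
\end{equation}
Here $h_2,h_3$ are smooth periodic functions that differ at the troughs of $U$.
\end{lemma}

Replacing $\partial_x$ by $D$ in the $\rho_j$, define
\[
\Lambda(W)=J\Big(\rho_4+\sum_{j\le3}a_j\big(z(\delta t,\delta y)\big)\rho_j\Big),\qquad\mathcal E(t)=\int_\R\Lambda(W|W^a)\,dy .
\]
Let $Q^\delta(V)=\int\Lambda''(W^\delta)(V,V)\,dy$, computed with $z\equiv z_*$, and $Q=Q^0$. Sesquilinear forms are antilinear in their first argument.

\begin{lemma}\label{coer}
For all $\xi$ and $V\in\cX^2_\xi$, we have $Q_\xi(V)\ge\theta\|V\|_2^2$.
\end{lemma}

\begin{proof}
For $v,\psi\in C_c^\infty$, the variation $(v,\psi_y)$ of $W^0$ produces the variation $w=v-\psi U_x$ of $u$ as a function of $x$. Since $U$ is a critical point, $Q(v,\psi_y)$ equals \eqref{squares}. Because $\fa U_x=\fb U_x=0$, the functions $\fa w$ and $\fb w$ are expressions in $v$ and $k=\psi_y$ with periodic coefficients. Such $k$ are dense in $H^1$, so the identity holds for all $(v,k)$. It therefore holds in each fiber, with the integral taken over a period, $w=e^{i\xi y}v-\psi U_x$ and $\psi_y=e^{i\xi y}k$.

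Suppose that $Q_\xi(V)=0$. Then $\fa w=h_2\fb w=h_3\fb w$, so $\fb w$ vanishes near a trough. As $(\fb w)_x=U_xh_2\fb w$, both $\fb w$ and $\fa w$ vanish identically, and $w$ is a multiple of $U_x$. If $\xi=0$, periodicity of $v$ forces $k=0$ and $v\in\C U_x$. If $\xi\ne0$, it forces $v=kU_x/(i\xi)$. In both cases the definition of $\cX^2_\xi$ gives $V=0$. Thus $Q_\xi$ is positive definite. It is continuous in $\xi$ and satisfies $Q_\xi(V)\ge\theta\|V\|_2^2-C\|V\|_1^2$, so the uniform bound follows by compactness.
\end{proof}

\subsection{Energy balance}

We collect error terms in
\[
\cR=(\eta+\delta+\fn)\|V\|_4^2+\varrho\|V\|_4+\varrho^2 .
\]

\begin{proposition}\label{energy}
For small $\eta,\delta,\fn$, the energy $\mathcal E$ is comparable to $\|V\|_2^2$, and
\begin{equation}\label{dE}
\frac{d\mathcal E}{dt}=\delta B(V)+O(\delta\cR).
\end{equation}
Here $B$ is a fixed form whose fibers on $\cX^4_\xi$ are continuous in $\xi$ and satisfy
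\begin{align}
B_\xi(V)&\le-\theta\|V\|_4^2+C\|V\|_2^2,\label{gard}\\
\Re Q^\delta_\xi(V,\cL^\delta_\xi V)&=\delta B_\xi(V)+O(\delta^2)\quad\text{for smooth }V.\label{QB}
\end{align}
\end{proposition}

\begin{proof}
We have $\mathcal E=\frac12Q(V)+O((\eta+\delta+\fn)\|V\|_2^2)$, so the first claim follows from Lemma \ref{coer}.

Let $\varphi_j$ be the KdV flux of $\rho_j$. In phase coordinates, $J\rho_j$ has flux $\varphi_j-\sigma\rho_j$. Let $\Lambda_u$ be the variational derivative of $\Lambda$ in $u$; it equals $JD^4u$ plus an expression in $u,Du,D^2u$ that is affine in $D^2u$. Put $\mathbf f(Z)=(f(Z),\sigma_y)$, and let $\Lambda_t$ be the explicit time derivative. For arbitrary $Z$, and modulo $y$-derivatives,
\[
\Omega(Z):=\Lambda_t(W)+\Lambda'(W)\mathbf f(Z)\equiv\delta G(Z),
\]
where
\[
G=\sum_{j\le3}\big[(\partial_Ta_j)J\rho_j+(\partial_Ya_j)(\varphi_j-\sigma\rho_j)\big]-\Lambda_u(W)(D^2u+D^4u).
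\]
The flux $\varphi_4$ does not appear because the coefficient of $\rho_4$ is constant. Using $W_t=\mathbf f(Z)$ and $W^a_t=\mathbf f(Z^a)+(R,0)$, the chain rule gives
\[
\partial_t\big[\Lambda(W|W^a)\big]=\Omega(Z|Z^a)-\Lambda'(W^a)\mathbf f(Z|Z^a)-\Lambda''(W^a)\big((R,0),V\big).
\]
The second component of $\mathbf f$ is linear. Integrating in $y$, we obtain
\begin{equation}\label{relid}
\frac{d\mathcal E}{dt}=\delta\int G^a(Z|Z^a)-\int\Lambda''(W^a)\big((R,0),V\big),\qquad G^a=G-\delta^{-1}\Lambda_u(W^a)f .
\end{equation}
The last integral is $O(\delta\varrho\|V\|_2)$.

By Lemma \ref{sos}, the profile $\Lambda_u(\tilde W)$ vanishes at $\delta=0$. So by Proposition \ref{approx}(a), $\delta^{-1}\Lambda_u(W^a)$ is within $O(\eta+\delta)$ in $L^\infty$ of a fixed periodic function. Also $\partial_Ta_j,\partial_Ya_j=O(\eta)$. Hence the Hessian of $G^a$ at $Z^a$ has coefficients within $O(\eta+\delta)$ of their values at $\eta=\delta=0$. Let $\mathcal B(V,s)$ be one half of the integral of this limiting Hessian, and put $B(V)=\mathcal B(V,s^0(V))$.

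The density $G^a$ has total degree at most two in $(u_{yy},u_{yyy},u_{yyyy})$, and its remaining arguments vary by $O(\fn)$ in $L^\infty$. The cubic Taylor remainder therefore contributes $O(\fn(\|V\|_4+\fn)^2)$. Together with \eqref{s} and \eqref{s2eq}, this gives \eqref{dE}.

The only term of $B$ that is quadratic in $v_{yyyy}$ is $-X^{-7}\int v_{yyyy}^2$, so \eqref{gard} follows by interpolation. Finally, \eqref{relid} is an algebraic identity once $V_t$ is replaced by $\mathbf f(Z)-\mathbf f(Z^a)-(R,0)$. For $Z^a=Z^\delta$ and $s=s^\delta(V)$, its quadratic terms give \eqref{QB}.
\end{proof}

\section{Spectrum at the origin and averaged dissipation}\label{s4}

\begin{lemma}\label{skew}
The operator $\cL^0_\xi$ is skew-adjoint on $(\cX^2_\xi,Q_\xi)$, with compact resolvent. Its nonzero eigenvalues are simple, and their eigenvectors satisfy
\begin{equation}\label{diag}
B_\xi(V)=\Re\lambda_1\,Q_\xi(V)\le\Ind(X)\,Q_\xi(V).
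\end{equation}
Its kernel is trivial for $\xi\neq0$. For $\xi=0$ it is spanned by the three vectors $\partial_{z_j}(U,z_1)$ at $z_*$.
\end{lemma}

\begin{proof}
Skew-symmetry is \eqref{QB} at $\delta=0$. The operator is $-X^{-3}\partial_y^3$ up to relatively compact terms, so $\cL^0_\xi-\lambda$ is Fredholm of index zero. The first claim follows.

Reparametrizing the wave train gives $L^\delta(\psi DU^\delta)+\tilde L^\delta\psi_y=0$. For $\xi\ne0$, the isomorphism $(v,k)\mapsto v-(i\xi)^{-1}kDU^\delta$ therefore conjugates $\cL^\delta_\xi$ to $L^\delta_\xi$. For $\xi=0$, the range of $\cL^\delta_0$ lies in $\{k=0\}$, on which $\cL^\delta_0$ is the operator induced by $L^\delta_0$ modulo $DU^\delta$. These identifications are smooth in $\delta$. They preserve nonzero eigenvalues, their multiplicities and $\lambda_1$.

Now differentiate \eqref{QB} at $\delta=0$, with $V$ an eigenvector. The derivative of $Q^\delta_\xi$ contributes nothing, since the eigenvalue is imaginary. As $Q_\xi(V,\cdot)$ is a left eigenvector, the remaining term is $\Re\lambda_1Q_\xi(V)$.

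For $\xi\neq0$ the kernel is trivial by Proposition \ref{known}(ii). For $\xi=0$, a kernel element gives a solution $(w,s)$, $w=v-kyU_x$, of the third-order equation $L^0w+sU_x=0$. Such solutions form a four-dimensional space, spanned by the variations of cnoidal waves in $z$ and in position. The constraint $\av{\Phi v}=0$ removes the translation.
\end{proof}

\subsection{Reduction to a relaxation matrix}

Let $\ell^\delta V=\av{m'(W^\delta)V}\in\C^3$, $A=\bar F'(z_*)$ and $b=\nabla\bar S(z_*)$. Linearizing \eqref{bal} gives
\begin{equation}\label{linbal}
\ell^\delta\cL^\delta_\xi V=-i\xi\av{F'_\xi(V,s^\delta_\xi(V))}+\delta\av{S'_\xi V}e_3 ,
\end{equation}
where $F'$ and $S'$ are taken at $Z^\delta$.

\begin{lemma}\label{reduce}
For small $|\xi|$ and $\delta\ge0$ there are triples $\ell^\delta_\xi$ of smooth functionals and matrices
\[
\cM^\delta_\xi=-i\xi A^\delta_\xi+\delta\,e_3(b^\delta_\xi)^T,\qquad A^0_0=A,\quad b^0_0=b,
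\]
analytic in $\xi$ and smooth in $\delta$, with $\cM^\delta_{-\xi}=\overline{\cM^\delta_\xi}$, such that
\begin{equation}\label{ell}
\ell^\delta_\xi\cL^\delta_\xi=\cM^\delta_\xi\ell^\delta_\xi,\qquad\ell^\delta_\xi-\ell^\delta=O(\xi)+e_3O(\delta).
\end{equation}
The $O(\cdot)$ terms are smooth functionals. In a suitable real basis, $A=\operatorname{diag}(\alpha_1,\alpha_2,\alpha_3)$ and $e_3b^T=-\omega\omega^T$, where $\omega\in\R^3$ has no zero component.
\end{lemma}

\begin{proof}
The perturbation in $\delta$ is singular, so we first check that the spectral projection is regular. Let $\mathcal D$ act as $-X^{-3}(\partial_y+i\xi)^3-\delta X^{-4}(\partial_y+i\xi)^4$ on the Fourier modes $|j|\ge2$ of $v$, and as the identity on the other modes and on $k$. For small complex $\xi$, its symbol has size $|j|^3(1+\delta|j|)$. So $\mathcal D^{-1}$ gains three derivatives uniformly, and it is Lipschitz in $\delta$ as an operator gaining two. Each further $\delta$-derivative costs one more derivative. The operator $\mathcal K=\cL^\delta_\xi-\mathcal D$ has order two, and
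\[
\cL^\delta_\xi-\lambda=\big(1+(\mathcal K-\lambda)\mathcal D^{-1}\big)\mathcal D .
\]
The first factor is norm-continuous in $(\xi,\delta)$ on each Sobolev space. At $(\xi,\delta)=(0,0)$ it is invertible for $\lambda$ on a small circle about $0$, and hence it is so nearby. The Riesz projection $\Pi$ thus has rank three, is analytic in $\xi$, gains three derivatives, and is smooth in $\delta$ with a finite loss of derivatives. Since $\Pi=\Pi^N$ for every $N$, it is smooth in $\delta$ as a smoothing operator.

Put $\ell^\delta_\xi=\ell^\delta\Pi$. By \eqref{linbal}, the first two rows of $\ell^\delta$ are left null vectors of $\cL^\delta_0$, and the third is one when $\delta=0$. Left null vectors are fixed by $\Pi$, which gives the second part of \eqref{ell}. At $(0,0)$, $\ell^0$ maps $\partial_{z_j}(U,z_1)$ to $e_j$. So $\ell^\delta$ has an inverse $\iota^\delta_\xi:\C^3\to\Ran\Pi$, and $\cM^\delta_\xi=\ell^\delta\cL^\delta_\xi\iota^\delta_\xi$ satisfies \eqref{ell}. Its stated form follows from \eqref{linbal}, because $s^0_0(\partial_{z_j}(U,z_1))=\partial_{z_j}c$.

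By Proposition \ref{known}(ii), $A$ has the distinct real eigenvalues $\alpha_j$. Write $e_3b^T=(x_jy_k)$ in an eigenbasis. For the $j$th eigenvalue of $\cM^\delta_\xi$, first-order perturbation theory gives $\lambda_1\to x_jy_j$ as $\xi\to0$. Hence $x_jy_j\le\Ind(X)<0$, and rescaling the basis vectors makes $x=-y$.
\end{proof}

The last assertion is a symmetric form of the subcharacteristic conditions of \cite{NR,JNRZ1}. The next lemma upgrades the eigenvalue analysis of \cite[\S4]{JNRZ1} to uniform semigroup bounds. Let
\[
\mathcal A(\zeta,\delta)=-i\zeta A^\delta_{\delta\zeta}+e_3(b^\delta_{\delta\zeta})^T ,
\]
so that $\cM^\delta_{\delta\zeta}=\delta\mathcal A(\zeta,\delta)$.

\begin{lemma}\label{semi}
Fix $M\ge1$. For $|\zeta|\le M$, small $\delta\ge0$ and $T\ge0$,
\[
|e^{T\mathcal A}|\lesssim e^{-\theta\zeta^2T},\qquad
|\zeta||e^{T\mathcal A}|+|e^{T\mathcal A}e_3|\lesssim\mathcal G(T,\zeta):=|\zeta|e^{-\theta\zeta^2T}+e^{-\theta T}.
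\]
\end{lemma}

\begin{proof}
We have $\mathcal A(\zeta,0)=-i\zeta A-\omega\omega^T$, and no eigenvector of $A$ is orthogonal to $\omega$. For $\zeta\ne0$ all eigenvalues therefore have negative real part. By compactness this settles $\zeta_0\le|\zeta|\le M$, for any $\zeta_0>0$ and small $\delta$.

The matrix $\mathcal A(0,\delta)$ has rank one, with eigenvector $e_3$ and eigenvalue close to $-|\omega|^2$. For small $\zeta$, this eigenvalue stays simple and stable. On the complementary invariant plane, $\mathcal A$ is $\zeta$ times an analytic matrix, which at $(0,0)$ is $-i$ times the compression of $A$ to $\omega^\perp$. A unit eigenvector $r$ of this compression satisfies $(A-\beta)r=d\,\omega$, with $d\ne0$ by the observation above. In particular the eigenvalues $\beta$ are simple. Thus $\mathcal A$ is uniformly diagonalizable, with two small eigenvalues
\[
-i\beta_j(\delta)\zeta-\nu_j(\delta)\zeta^2+O(\zeta^3).
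\]
The symmetry $\mathcal A(-\zeta,\delta)=\overline{\mathcal A(\zeta,\delta)}$ makes $\beta_j$ and $\nu_j$ real. Second-order perturbation theory gives $\nu_j(0)=d^2>0$. Finally, the components of $e_3$ along these two modes are $O(\zeta)$.
\end{proof}

We shall use the elementary bounds
\begin{equation}\label{kern}
\begin{gathered}
\|e^{-\theta\zeta^2T}\|_{L^2(|\zeta|\le M)}\lesssim(1+T)^{-1/4},\\
\|\mathcal G\|_{L^2(|\zeta|\le M)}\lesssim(1+T)^{-3/4},\qquad\|\mathcal G\|_{L^\infty(|\zeta|\le M)}\lesssim(1+T)^{-1/2}.
\end{gathered}
\end{equation}

\subsection{Averaged dissipativity}

For Hermitian forms $\sK_\xi$ on $\cX^2_\xi$ and $\sH$ on $\C^3$, write
\[
\dot\sK_\xi(V)=2\Re\sK_\xi(V,\cL^0_\xi V),\qquad\dot\sH_\xi(V)=2\Re\sH\big(\ell^0_\xi V,-iA^0_\xi\ell^0_\xi V\big).
\]

\begin{proposition}\label{aver}
There exist $\xi_1>0$, a form $\sH$, and forms $\sK_\xi$, piecewise constant in $\xi$ and given by finite sums of products of smooth functionals, such that
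\begin{equation}\label{neg}
B_\xi(V)+\dot\sK_\xi(V)+\mathbf 1_{|\xi|\le\xi_1}\dot\sH_\xi(V)\le-\theta\|V\|_4^2,\qquad V\in\cX^4_\xi,\quad|\xi|\le\pi .
\end{equation}
\end{proposition}

\begin{proof}
For fixed $\sK$ and $\sH$, the three forms are continuous in $\xi$ on $\cX^4_\xi$. By compactness it suffices to treat each $\xi$ separately, using $\sH$ only at $\xi=0$.

Let $\pi_\tau$ be the orthogonal projection onto the eigenspace of $\cL^0_\xi$ for the eigenvalue $i\tau$, and let $\pi^\perp=1-\sum_{|\tau|\le N}\pi_\tau$. Since $\cX^4_\xi$ embeds compactly in $\cX^2_\xi$, the norm of $\pi^\perp:\cX^4_\xi\to\cX^2_\xi$ tends to zero as $N\to\infty$. By \eqref{gard}, we can fix $N$ so that $B_\xi(\pi^\perp V)\le-\theta\|\pi^\perp V\|_4^2$. Now
\[
B_\xi(V)=\sum_{|\tau|\le N}B_\xi(\pi_\tau V)+B_\xi(\pi^\perp V)+\sum_{|\tau|\le N}\Re B_\xi(\pi_\tau V,V_\tau),
\]
where $V_\tau=(1-\pi_\tau+\pi^\perp)V\in\Ran(1-\pi_\tau)$. Define
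\[
\sK_\xi(V)=-\sum_{|\tau|\le N}\Re B_\xi\big(\pi_\tau V,(\cL^0_\xi-i\tau)^{-1}V_\tau\big),
\]
with the inverse taken on $\Ran(1-\pi_\tau)$. The eigenvectors are smooth, so by elliptic regularity this is a finite sum of products of smooth functionals. The derivative $\dot\sK_\xi$ cancels the last sum in the decomposition of $B_\xi$. For $\xi\ne0$, \eqref{neg} now follows from \eqref{diag} and (S).

For $\xi=0$ it remains to treat $B_0(\pi_0V)$. This is a Hermitian form $(B_{jk})$ in $\ell^0_0V$, which we write in the eigenbasis of $A$. The basis vectors correspond under $\iota^0_0$ to limits of eigenvectors of $\cL^0_\xi$ as $\xi\to0$. So \eqref{diag} and (S) give $B_{jj}<0$. The form $\dot\sH_0$ has entries $i(\alpha_j-\alpha_k)\sH_{jk}$. The choice $\sH_{jk}=iB_{jk}/(\alpha_j-\alpha_k)$ for $j\ne k$, $\sH_{jj}=0$, is Hermitian and cancels the off-diagonal entries.
\end{proof}

\subsection{Whitham's modulation equations}

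The following proof is a simple model of the argument in Section \ref{s5}.

\begin{proposition}\label{global}
If $\eta=\|z(0)-z_*\|_{L^1\cap H^n}$ is small, the solution of \eqref{wh} is global and satisfies \eqref{zdecay}.
\end{proposition}

\begin{proof}
Use the basis of Lemma \ref{reduce}, and let $\tilde z=z-z_*$. Near $z_*$ the system is strictly hyperbolic, so it has a smooth symmetrizer equal to the identity at $z_*$. The associated $H^n$ energy has derivative $-\|\omega\cdot\tilde z\|_{H^n}^2+O(\|\tilde z\|_{H^n}^3)$. As above, choose $\sH'$ with
\[
2\Re\sH'(p,-iAp)-|\omega\cdot p|^2=-\textstyle\sum_j\omega_j^2|p_j|^2,
\]
and add $\int_{|\zeta|\ge M}\zeta^{-1}\sum_{j\le n}\zeta^{2j}\,\sH'(\hat{\tilde z})\,d\zeta$ to the energy. The factor $\zeta^{-1}$ compensates for the derivative on the nonlinear flux. For large $M$, and while $\|\tilde z\|_{H^n}$ is small, we obtain a functional $\mathcal F$ comparable to $\|\tilde z\|^2_{H^n}$ with
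\[
\mathcal F'+\theta\mathcal F\lesssim\|\hat{\tilde z}\|^2_{L^2(|\zeta|\le M)} .
\]
The nonlinear terms in \eqref{wh} are a $Y$-derivative and a multiple of $e_3$. So Lemma \ref{semi} with $\delta=0$ gives, for $|\zeta|\le M$,
\[
|\hat{\tilde z}(T,\zeta)|\lesssim\eta e^{-\theta\zeta^2T}+\int_0^T\mathcal G(T-T',\zeta)\|\tilde z(T')\|_{L^2}^2\,dT' .
\]
By \eqref{kern}, $\Theta=\sup(1+T)^{1/4}\|\tilde z\|_{H^n}$ satisfies $\Theta\lesssim\eta+\Theta^2$. We conclude by continuity.
\end{proof}

\section{Nonlinear stability and modulation}\label{s5}

\subsection{Slow variables}

For normalized $Z$ and $|\xi|\le\xi_1$, define
\[
p[Z]=\ell^\delta_\xi(W-W^\delta)^{\vee}+m(W|W^\delta)^{\wedge}
=\big(m(W)-m(W^\delta)\big)^{\wedge}+(\ell^\delta_\xi-\ell^\delta)(W-W^\delta)^{\vee},
\]
where $^\wedge$ and $^\vee$ denote the Fourier and Bloch transforms. The quadratic term is included in order to keep the conservation form. With $r_1$ from Proposition \ref{approx}(c), set
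\[
p=p[Z]-p[Z^a]+\hat r_1e_2 .
\]
Lemma \ref{quad} gives
\begin{equation}\label{pV}
\|p-\ell^0_\xi\check V\|_{L^2_\xi}\lesssim(\eta+\delta+\fn)\fn+\varrho,\qquad\|p-p[Z]\|_{L^2_\xi}\lesssim\mu .
\end{equation}

\begin{lemma}\label{slow}
Both $p[Z]$ and $p$ solve equations of the form
\begin{equation}\label{peq}
\partial_tp=\cM^\delta_\xi p+\xi g+\delta g'e_3 .
\end{equation}
For $p[Z]$, we have $\|(g,g')\|_{L^\infty_\xi}\lesssim(\mu+\fn)^2$. For $p$, we have $(g,g')=g^{\rm nl}+g^{\rm res}$, with
\[
\|g^{\rm nl}\|_{L^\infty_\xi}\lesssim(\mu+\fn)\fn,\qquad\|g^{\rm nl}\|_{L^2_\xi}\lesssim(\eta+\fn)\fn,\qquad\|g^{\rm res}\|_{L^2_\xi}\lesssim\varrho .
\]
\end{lemma}

\begin{proof}
Consider any normalized $Z$ solving \eqref{lag} with a residual $R$. Differentiate the second formula for $p[Z]$ using \eqref{bal} and \eqref{pert}. By \eqref{linbal} and \eqref{ell}, the linear terms add up to $\cM^\delta_\xi\ell^\delta_\xi(W-W^\delta)^\vee$. Thus
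\begin{align*}
\partial_tp[Z]-\cM^\delta_\xi p[Z]={}&-\cM^\delta_\xi\,m(W|W^\delta)^\wedge+(\ell^\delta_\xi-\ell^\delta)\big(\Gamma(\cN[Z]+R)\big)^\vee\\
&-i\xi\big(F(Z|Z^\delta)+\partial_\sigma F(Z^\delta)\,\gamma(\cN[Z]+R)\big)^\wedge\\
&+\delta\,S(W|W^\delta)^\wedge e_3+\big((0,J,Ju)R\big)^\wedge .
\end{align*}
By Lemma \ref{reduce}, every term except the last has the form $\xi g+\delta g'e_3$, where $g,g'$ are tests of $R$ and of the expressions $q[Z]$ in Lemma \ref{quad}. For the exact solution $R=0$, and the first claim follows.

For $Z^a$, the third component of the last term is $\delta\,O(\varrho)$ in $L^2_\xi$, and the second is $\partial_t\hat r_1+i\xi\hat r_2$. In the equation for $p$, the term $\partial_t\hat r_1$ cancels and leaves $-\cM^\delta_\xi\hat r_1e_2$, which also has the required form. The bounds follow from Proposition \ref{approx} and Lemma \ref{quad}.
\end{proof}

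\subsection{The uniform damping estimate}

Write $|p|_{\rm low}=\|p\|_{L^2(|\xi|\le M\delta)}$, and regard all quantities as functions of $T=\delta t$.

\begin{proposition}\label{damp}
There exist $M$ and $\eta_1>0$ such that, for small $\eta$ and $\delta$ and as long as $\fn\le\eta_1$,
\begin{equation}\label{damping}
\fn(T)^2\lesssim e^{-\theta T}\fn(0)^2+\varrho(T)^2+\int_0^Te^{-\theta(T-T')}|p(T')|_{\rm low}^2\,dT' .
\end{equation}
\end{proposition}

\begin{proof}
Until $M\geq1$ is chosen, all constants are independent of it. Let
\[
\mathcal F=\mathcal E+\delta\int\sK_\xi(\check V)\,d\xi+\delta\int_{M\delta\le|\xi|\le\xi_1}\xi^{-1}\sH(p)\,d\xi .
\]
By \eqref{pV}, the last two terms are $O((\delta+M^{-1})(\|V\|_2^2+\varrho^2))$.

By \eqref{pert}, $V_t=\cL^\delta V+\Gamma(\cN[Z]-\cN[Z^a]-R)$. Since $\sK_\xi$ involves only smooth functionals, Lemma \ref{quad} gives
\[
\frac d{dt}\int\sK_\xi(\check V)\,d\xi=\int\dot\sK_\xi(\check V)\,d\xi+O(\cR).
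\]
On the domain of the third term of $\mathcal F$, equation \eqref{peq} reads
\[
\xi^{-1}\partial_tp=-iA^0_\xi p+O(\delta+M^{-1})p+O(|g|+|g'|).
\]
By Lemma \ref{slow} and \eqref{pV}, the derivative of that term is
\[
\delta\int_{M\delta\le|\xi|\le\xi_1}\dot\sH_\xi(\check V)\,d\xi+O\big(\delta\cR+\delta M^{-1}\|V\|_2^2\big).
\]
Extending this integral to all $|\xi|\le\xi_1$ costs $O(\delta|p|_{\rm low}^2+\delta\cR)$, again by \eqref{pV}. Adding \eqref{dE} and applying \eqref{neg}, we find
\[
\frac{d\mathcal F}{dT}\le-\theta\|V\|_4^2+C\big(M^{-1}+\eta+\delta+\fn\big)\|V\|_4^2+C\big(\varrho\|V\|_4+\varrho^2+|p|^2_{\rm low}\big).
\]
Fix $M$ large, and then $\eta,\delta,\eta_1$ small. Then
\[
\theta\|V\|_2^2-C\varrho^2\le\mathcal F\le C(\|V\|_2^2+\varrho^2),\qquad
\frac{d\mathcal F}{dT}+\theta\mathcal F\lesssim\varrho^2+|p|_{\rm low}^2 .
\]
Gronwall's lemma and \eqref{s} give \eqref{damping}.
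\end{proof}

\subsection{Proofs of the theorems}

Theorem \ref{t1} concerns the case $\eta=0$ of the data in Theorem \ref{t2}. Put
\[
\eps=\|w_0\|_{H^2},\qquad\nu=\eta/\delta+\|w_0\|_{L^1\cap H^2},
\]
so that $\delta\nu\lesssim E_0$.

\begin{lemma}\label{init}
For small $E_0$ and $\delta$ there is a $\Psi$ for which $Z$ is normalized, and
\begin{equation}\label{initial}
\fn(0)\lesssim\eps+\delta^{1/2}\eta,\qquad\|p[Z](0)\|_{L^\infty_\xi}\lesssim\nu .
\end{equation}
The solution and $\Psi$ can be continued, with $\fn$ continuous, as long as $\fn\le\eta_1$.
\end{lemma}

\begin{proof}
Let $\psi^\flat=\partial_y^{-1}(P-1)(z_1(0,\delta\,\cdot)-X)$, which is $O(\delta\eta)$ in $H^3$. Define $\Psi^a$ by $\Psi^a(0)=\Psi_0+\psi^\flat$ and $\Psi^a_t=\sigma^a$; then $\Psi^a_y=J^a$. The function $u^a\circ(\Psi^a)^{-1}$ is smooth and bounded, and it solves \eqref{ks} up to an error in $H^2$. Its difference from $u$ solves a semilinear parabolic equation with data in $H^2$. By standard theory this difference is continuous in $H^2$, is smooth for $t>0$, and exists as long as its $H^2$ norm stays finite.

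We seek $\Psi=\Psi^a+\psi$, with $\psi\in\Ran P$, such that $P(\Phi(u(t,\Psi^a+\psi)-u^a))=0$. The derivative of the left side with respect to $\psi$ is $P\Phi\,u_x(t,\Psi)$, which is close to $\kappa$ on $\Ran P$ when $\eta$ and $\|V\|_2$ are small. At $t=0$ and $\psi=0$, the function $u(0,\Psi^a)-u^a$ is $O(\eps+\delta^{1/2}\eta)$ in $H^2$. The implicit function theorem gives $\psi(0)$ of this size, hence the first bound in \eqref{initial}, and it continues $\psi$ in time. Since $\psi_t=s$, a bound on $\fn$ controls $\psi$ on bounded time intervals, and so excludes blow-up.

For the second bound, let $[g]=\|\hat g\|_{L^\infty}$. This norm is controlled by $\|g\|_{L^1}$, and both $P$ and multiplication by smooth periodic functions are bounded for it. Put $\tilde\psi=\psi^\flat+\psi(0)$, and write $\Psi(0,y)=\Psi_0(y+\phi(y))$. Then
\[
\phi=\tilde\psi/X+O\big(|\tilde\psi|(|\tilde\psi|+|z_1-X|)\big).
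\]
As $\|u(0,\Psi_0)-U^\delta\|_{L^1}\lesssim\nu$, Taylor's formula and the Cauchy--Schwarz inequality give
\[
u(0,\Psi(0))-U^\delta=\tilde\psi\,DU^\delta+g,\qquad\|g\|_{L^1}\lesssim\nu .
\]
The normalization now reads $\kappa\psi(0)=-P(\Phi(\psi^\flat DU^\delta+g))$. Since $[\psi^\flat]+[z_1-X]\lesssim\eta/\delta$, we get $[\psi(0)]\lesssim\nu$, and then $[W(0)-W^\delta]\lesssim\nu$. This bounds the linear part of $p[Z](0)$. The quadratic part is $O((\mu+\fn)^2)=O(\nu)$ at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We work on the maximal interval on which $\fn\le\eta_1$, and set
\[
\Theta_1(T)=\sup_{T'\le T}\fn(T'),\qquad\Theta_2(T)=\sup_{T'\le T}\delta^{1/2}(1+T')^{1/4}\fn(T').
\]
For $|\xi|\le M\delta$ and $\zeta=\xi/\delta$, Lemma \ref{semi} shows that solutions of \eqref{peq} satisfy
\[
|p(T)|\lesssim e^{-\theta\zeta^2T}|p(0)|+\int_0^T\mathcal G(T-T',\zeta)\big(|g|+|g'|\big)(T')\,dT' .
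\]
We use this twice, with \eqref{kern} and $d\xi=\delta\,d\zeta$.

First apply it to $p[Z]$, whose equation has no residual. By \eqref{initial},
\begin{equation}\label{low0}
|p[Z](T)|_{\rm low}\lesssim\frac{\delta^{1/2}\nu}{(1+T)^{1/4}}+\delta^{1/2}\int_0^T\frac{(\mu+\fn)^2(T')}{(1+T-T')^{3/4}}\,dT' .
\end{equation}
Since $\mu+\fn\le(\eta+\Theta_2)\delta^{-1/2}(1+T')^{-1/4}$, this and \eqref{pV} give
\begin{equation}\label{low1}
|p(T)|_{\rm low}\lesssim\delta^{-1/2}(1+T)^{-1/4}\big(E_0+(\eta+\Theta_2)^2\big).
\end{equation}
Inserting \eqref{low1} in \eqref{damping} yields $\Theta_2\lesssim E_0+(\eta+\Theta_2)^2$. As $\Theta_2(0)\lesssim E_0$, we obtain $\Theta_2\lesssim E_0$ by continuity.

Next apply it to $p$ itself. We measure $p(0)$ and $g^{\rm res}$ in $L^2_\xi$, and $g^{\rm nl}$ in $L^\infty_\xi$. This gives
\begin{align}
|p(T)|_{\rm low}&\lesssim\eps+\delta^{1/2}\eta+\int_0^T\frac{\varrho(T')\,dT'}{(1+T-T')^{1/2}}+\delta^{1/2}\int_0^T\frac{((\mu+\fn)\fn)(T')}{(1+T-T')^{3/4}}\,dT'\notag\\
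&\lesssim\eps+\delta^{1/2}\eta+\delta^{3/2}\eta(1+T)^{1/4}+E_0\Theta_1 ,\label{low2}
\end{align}
where we used $\int_0^T(1+T-T')^{-3/4}(1+T')^{-1/4}dT'\lesssim1$. Using \eqref{low2} for $T\le\delta^{-4}$ and \eqref{low1} for $T\ge\delta^{-4}$, we get for all $T$
\[
|p(T)|_{\rm low}\lesssim\eps+\delta^{1/2}E_0+E_0\Theta_1 .
\]
By \eqref{damping} the same bound holds for $\Theta_1$. For small $\eta_0$ it follows that $\Theta_1\lesssim\eps+\delta^{1/2}E_0$, and hence that $\Theta_1\le\eta_1/2$. The solution is therefore global. Finally, Proposition \ref{approx}(a) gives
\[
\|Z-Z^{\rm mod}\|_{H^2}\lesssim\fn+\delta\mu,\qquad\|Z-Z^\delta\|_{H^2}\lesssim\fn+\mu .
\]
The bounds on $\Theta_1$ and $\Theta_2$ now give \eqref{main1} and \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Here $\eta=\mu=\varrho=0$ and $p=p[Z]$. Estimates \eqref{low2} and \eqref{damping} give $\Theta_1\lesssim\eps$, which is the first bound. For the second, assume $w_0\ne0$, and let
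\[
\Theta_3(T)=\sup_{T'\le T}\frac{\fn(T')}{\eps e^{-\theta T'/2}+\delta^{1/2}\nu(1+T')^{-1/4}},
\]
with $\theta$ as in \eqref{damping}. Since $\eps\le\nu$, \eqref{low0} gives
\[
|p(T)|_{\rm low}\lesssim\delta^{1/2}\nu(1+T)^{-1/4}\big(1+(\eps+\delta\nu)\Theta_3^2\big).
\]
By \eqref{damping}, $\Theta_3\lesssim1+E_0\Theta_3^2$. As $\Theta_3(0)\lesssim1$, continuity gives $\Theta_3\lesssim1$.
\end{proof}

\appendix
\section{Factorization of the second variation}\label{app}

We prove Lemma \ref{sos}. Positivity of this second variation is known through the spectral theory of the Lax pair \cite{DK,ND,BdR}. The direct argument below is in the spirit of the one given by Gallay and Pelinovsky \cite{GP} for the defocusing Schr\"odinger equation.

Let $\phi=U-c$, and let primes denote $x$-derivatives. There are $\phi_1<\phi_2<\phi_3$ with zero sum such that $\phi$ oscillates between $\phi_2$ and $\phi_3$, and
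\[
\phi'^2=-\tfrac13(\phi-\phi_1)(\phi-\phi_2)(\phi-\phi_3)=2\alpha\phi-\tfrac13\phi^3+2\beta,\qquad\phi''=\alpha-\tfrac12\phi^2 .
\]
At $\phi$, the variational derivatives of $\rho_3$ and $\rho_4$ are $-\alpha$ and
\[
\phi''''+\tfrac53\phi\phi''+\tfrac56\phi'^2+\tfrac5{18}\phi^3=\tfrac13(\alpha\phi-\beta).
\]
So, for every $\lambda\in\R$, $U$ is a critical point of the integral of
\[
\rho_4+\lambda\rho_3-\tfrac13\alpha\rho_2+(\tfrac13\beta+\lambda\alpha)\rho_1,\quad\text{evaluated at }u-c .
\]
Up to a constant, this density has the form $\rho_4+\sum_{j\le3}a_j\rho_j$ in the variable $u$. Its second variation is
\[
Q_\lambda(w)=\int w''^2+(\lambda-\tfrac53\phi)w'^2+(\tfrac43\alpha-\lambda\phi)w^2 .
\]

Suppose first that $w$ is supported away from the zeros of $\phi'$, and put $\vartheta=\lambda+\phi/3$. Integrating by parts,
\[
Q_\lambda(w)-\int(\fa w)^2=\int\vartheta w'^2+\big(\tfrac13\alpha-\lambda\phi-\tfrac12\phi^2\big)w^2=\int\vartheta\Big(w'-\frac{\phi''}{\phi'}w\Big)^2,
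\]
because $(\vartheta\phi'')'/\phi'=\frac13\alpha-\lambda\phi-\frac12\phi^2$. Since $(\fb w)'=\phi'\fa w$, this says
\begin{equation}\label{SL}
Q_\lambda(w)=\int\frac{((\fb w)')^2+\vartheta(\fb w)^2}{\phi'^2}.
\end{equation}

Take $\lambda=-\phi_j/3$ with $j=2$ or $3$, and set
\[
g=\phi-\phi_j,\qquad d_j=\prod_{i\ne j}(\phi_j-\phi_i),\qquad\Delta_j=g^2-d_j .
\]
Then $\vartheta=g/3$. We have $\Delta_2>0$ because $d_2<0$, and $\Delta_3<0$ because $d_3>(\phi_3-\phi_2)^2$. From
\[
\phi'^2=-\tfrac13(g^3+3\phi_jg^2+d_jg),\qquad\phi''=-\tfrac16(3g^2+6\phi_jg+d_j),
\]
we get $2\phi'^2-2g\phi''=\frac13g\Delta_j$, that is, $(\Delta_j'/\phi'^2)'=\vartheta\Delta_j/\phi'^2$. Thus $\Delta_j$ is a nonvanishing solution of the Euler--Lagrange equation of \eqref{SL}. Jacobi's factorization gives
\[
Q_{-\phi_j/3}(w)=\int\frac1{\phi'^2}\Big((\fb w)'-\frac{\Delta_j'}{\Delta_j}\fb w\Big)^2=\int(\fa w-h_j\fb w)^2,\qquad h_j=\frac{2(\phi-\phi_j)}{\Delta_j}.
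\]
The two outer expressions are the forms of differential operators with smooth coefficients. These coefficients agree on a dense set, so the identity holds for all $w$.

Since $Q_\lambda$ is affine in $\lambda$, the choice $\lambda=-(\phi_2+\phi_3)/6$ gives \eqref{squares}. At a trough $\phi=\phi_2$, so $h_2=0\ne h_3$ there. \qed

\end{document}
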